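\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\FF{{\mathbb F}}
\def\cR{{\mathcal R}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\begin{document}
\title{Rigidity of Asymptotically Complex and Quaternionic Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete Riemannian manifold which is asymptotic to $\CC H^m$, $m\ge10$, or to $\HH H^m$, $m\ge12$, and whose Ricci curvature is at least that of the model, is isometric to the model. The manifold need not be K\"ahler, spin or Einstein, and the decay rate required of the metric is optimal. The proof rests on a nonlinear Bochner inequality for maps into the symmetric space.
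\end{abstract}

\section{Introduction}
This paper concerns the rigidity of symmetric spaces of rank one under a lower bound on the Ricci curvature. The real hyperbolic case is well understood. After the spinorial results of Min-Oo \cite{Mi} and the work of Qing \cite{Q} on Einstein metrics, Shi and Tian \cite{ST} showed that an $(n+1)$-manifold with $Ric\ge -ng$, a pole and a large convex geodesic sphere is hyperbolic if its sectional curvatures are $-1+O(e^{-\alpha\rho})$ with $\alpha>2$. When $n=3$ they need an extra integral condition. The pole was later removed \cite{DJ,HQS,LQS}. Shi and Tian asked for a similar theorem for asymptotically symmetric spaces. In particular, they expected one for K\"ahler manifolds whose curvature approaches that of $\CC H^m$ fast enough.

Their argument ends with the Bishop--Gromov inequality, which is sharp only in constant curvature. For the other symmetric spaces, the results in the literature use extra structure in the interior. Herzlich \cite{He}, Boualem and Herzlich \cite{BH}, and Maerten and Minerbe \cite{MM} treat K\"ahler metrics by spinor methods, and Listing \cite{Li} treats almost Hermitian ones. Using Seiberg--Witten theory, Rollin \cite{Ro} proved that an Einstein metric on the $4$-ball asymptotic to $\CC H^2$ is complex hyperbolic. In higher dimensions Biquard \cite{Bi} proved uniqueness among nearby Einstein metrics. The global uniqueness problem is discussed in Matsumoto's survey \cite{Ma}. Here we settle the purely Riemannian question for all but finitely many spaces of rank one.

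Throughout the paper, $(M,g_0)=\FF H^m$ has sectional curvatures in $[-4,-1]$, and
\begin{equation}\label{dim}
\FF=\CC,\ m\ge10,\qquad\text{or}\qquad \FF=\HH,\ m\ge12 .
\end{equation}
Put $d=\dim_\RR\FF$, $N=dm$ and $K=N+3d-4$, so that $Ric(g_0)=-Kg_0$. Let $\rho$ be the distance from a point $o\in M$ and let $V=\cosh\rho$. Fix $\mu\in(0,1)$ and write $C^{k,\mu}_\delta=V^{-\delta}C^{k,\mu}$, with H\"older norms defined by $g_0$. A complete connected smooth manifold $(X,g)$ is {\it asymptotic to $M$ of order $\alpha$} if the complement of a compact set in $X$ can be identified with the complement of a ball in $M$ so that $g-g_0\in C^{2,\mu}_\alpha$. We call such an identification a chart. Our main result is:

\begin{theo}\label{main}
If $(X,g)$ is asymptotic to $M$ of order $\alpha>4$ and $Ric(g)\ge-Kg$, then $(X,g)$ is isometric to $M$. This is false for $\alpha=4$.
\end{theo}

Thus the threshold $2$ of \cite{ST} becomes $4$. For Einstein metrics any order is enough:

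\begin{coro}\label{einstein}
An Einstein manifold asymptotic to $M$ of some order $\alpha>0$ is isometric to $M$. In other words, the standard CR sphere of dimension at least $19$ and the standard quaternionic contact sphere of dimension at least $47$ each have exactly one asymptotically symmetric Einstein filling, among manifolds of all topological types.
\end{coro}

The question of Shi and Tian is phrased in terms of curvature. Let $|Rm-Rm_0|$ denote the pointwise distance from the curvature tensor of $g$ to the $O(N)$-orbit of the curvature tensor $Rm_0$ of $M$.

\begin{theo}\label{curv}
Let $(X^N,g)$ be a complete manifold with a pole, and let $r$ be the distance from the pole. Suppose that $Ric(g)\ge-Kg$ and that, for some $\alpha>6$,
\begin{equation}\label{decay}
|Rm-Rm_0|+\sum_{j=1}^4|\nabla^jRm|=O(e^{-\alpha r}).
\end{equation}
Then $(X,g)$ is isometric to $M$. The pole may be replaced by a compact domain with smooth, connected and simply connected boundary whose outward normal exponential map is a diffeomorphism onto the exterior.
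\end{theo}

There is also a version for compact manifolds. Let $B_R\subset M$ be the closed ball of radius $R$ about $o$ and let $S_R=\partial B_R$. The second fundamental form of a boundary is $\nabla\nu$, where $\nu$ is the outward unit normal.

\begin{theo}\label{ball}
Let $(X^N,g)$ be compact and connected, with $Ric(g)\ge-Kg$. Suppose that there is an isometry $\partial X\to S_R$ under which the second fundamental form of $\partial X$ is at least that of $S_R$. Then $X$ is isometric to $B_R$.
\end{theo}

In place of volume comparison, we solve a Dirichlet problem for a map $u$ into $M$. From $u$ we build a vector field $Y$ whose divergence is nonnegative and whose flux through the boundary is nonpositive. This is the pattern of Reilly's argument \cite{Re} (see also \cite{MW,QX}), applied to the Bochner formula of Eells and Sampson \cite{ES}. Three choices make it work. First, the Bochner formula is weighted by the tensor $T=\frac12(\Delta V^2)g_0-\nabla^2V^2$, so that the Bianchi identity removes all terms of first order in the deviation from an isometry. Second, we add a nonlinear form of Hardy's inequality, which outweighs the negative curvature terms. Third, $u$ is not harmonic. Its equation is chosen so that the leading terms cancel when $du$ is large and of rank one.

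The restriction \eqref{dim} comes from the numerical estimates in Lemmas \ref{mono} and \ref{box}. We doubt that it is necessary, but we have no proof for smaller $m$ or for the Cayley plane. We also do not know whether Theorem \ref{curv} holds for $4<\alpha\le6$.

In Section 2 we construct good charts at infinity and give the example with $\alpha=4$. In Section 3 we prove the Bochner inequality. In Section 4 we solve the Dirichlet problem, estimate the flux and deduce the theorems.

\section{Asymptotic structure at infinity}

We first fix notation on $M$. Put $\theta=\tanh\rho$, $e_0=\nabla\rho$ and $H=N+d-2$. The spheres $S_\rho$ have principal curvatures $\coth\rho$ and $2\coth2\rho$, with multiplicities $N-d$ and $d-1$. In particular $\Delta\rho\ge H$. Let $J_1,\dots,J_{d-1}$ be the complex structure, or a local basis of the quaternionic structure. We identify symmetric $2$-tensors with endomorphisms, and scalars with multiples of $I$. The maps
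$$h\mapsto h_+=\frac1d\Big(h-\sum_lJ_lhJ_l\Big),\qquad h\mapsto h_-=h-h_+$$
are parallel orthogonal projections. For a unit vector $e$, $\Pi_e=d\,(e\otimes e)_+$ is the projection onto the $\FF$-line through $e$. The curvature operator defined by $\cR(e\otimes e)=-R(\cdot,e)e$ is
\begin{equation}\label{R}
\cR h=\tr h-4h+3d\,h_+ .
\end{equation}
Hence $\cR I=K$ and $\la\cR h,h\ra\ge-4|h_-|^2$. Let $L=\nabla^*\nabla+2\cR$.

For a metric $g$ we write $E=Ric(g)+Kg$ and $\hat E=\frac12(\tr_gE)g-E$. The Bianchi identity says that $\hat E$ is divergence free. So every vector field $W$ satisfies the identity of Pohozaev type (cf. \cite{Sc})
\begin{equation}\label{poh}
\dv(\hat EW)=\big\la E,\tfrac12(\dv W)g-\nabla W\big\ra .
\end{equation}
In a chart we put $\gamma=g-g_0$ and $\Phi(R)=\int_{S_R}\hat E(\nabla\rho,\nu)$, the latter computed with $g$.

\begin{theo}\label{chart}
Let $X$ be asymptotic to $M$ of order $\alpha>0$. Suppose that $E=0$, or that $E\ge0$ and $\alpha>4$. Then there is a chart in which $\gamma\in C^{2,\mu}_\delta$ for some $\delta>4$, and
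\begin{equation}\label{fin}
\int V^2\big(|\gamma|^2+|\nabla\gamma|^2+|E|\big)<\infty,\qquad \lim_{R\to\infty}e^{2R}\Phi(R)=0 .
\end{equation}
\end{theo}

Note that \eqref{fin} would follow directly from the pointwise decay only for $\alpha>H/2+1$. We need the following linear fact.

\begin{lemm}\label{iso}
For $0<\delta\le5$, the operators $\nabla^*\nabla+K$ on vector fields and $L$ on symmetric $2$-tensors are isomorphisms $C^{k+2,\mu}_\delta\to C^{k,\mu}_\delta$ over $M$.
\end{lemm}
\begin{proof}
We have $-\Delta V^{-\delta}=\delta\big(N+(d-2-\delta)\theta^2\big)V^{-\delta}\ge15\,\delta V^{-\delta}$. By Kato's inequality, $V^{-\delta}$ is a barrier for the first operator. Since $2\cR\ge-8$, it is also a barrier for $L$ when $\delta\ge1$. In these cases the maximum principle and Schauder estimates give the claim. The remaining case is used only for Corollary \ref{einstein}. It is contained in Biquard's theorem that $L$ is an isomorphism for $0<\delta<H$ \cite[Chapter I]{Bi}.
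\end{proof}

\noindent{\bf Proof of Theorem \ref{chart}}: There are three steps.

\smallskip\noindent{\bf Step 1}: {\it A harmonic chart.} Fix $0<\delta<\min(\alpha,5)$, with $\delta>4$ if $\alpha>4$. Let $\chi$ be a cutoff function equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. On $M$ set
\begin{equation}\label{gR}
g_R=g_0+\chi(\rho-R)\gamma .
\end{equation}
Then $g_R\to g_0$ in $C^{2,\mu}_\delta$. Consider the tension field of $\exp(W):(M,g_R)\to(M,g_0)$ as a function of $g_R$ and of $W\in C^{3,\mu}_\delta$. Its derivative in $W$ at $(g_0,0)$ is $-(\nabla^*\nabla+K)$. For large $R$ the implicit function theorem therefore gives a harmonic diffeomorphism. After composing with it, we may assume that the chart is a harmonic map into $(M,g_0)$ and that $\gamma\in C^{2,\mu}_\delta$.

Let $h=g^{-1}-g_0^{-1}$, whose norms are comparable with those of $\gamma$. The Bochner formula for the chart $u$ reads $\Delta\,du=du\circ E+(\cR h)du$. Since $I+h=du\,du^T$, it gives
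\begin{equation}\label{Lh}
Lh=-2E+q,\qquad |q|\le C\big(|h|^2+|\nabla h|^2+|h||\nabla^2h|\big),
\end{equation}
where $q$ is a smooth function of the $2$-jet of $h$ vanishing to second order. If $E=0$, we apply Lemma \ref{iso} to a cutoff of $h$ and improve $\delta$ to $\min(2\delta,5)$. Repeating this, we reach $\delta>4$ in this case too.

\smallskip\noindent{\bf Step 2}: {\it Decay of $E$.} Take $W=e^{s\rho}\nabla\rho$ in \eqref{poh}. The eigenvalues of $e^{-s\rho}\big(\frac12(\dv W)g-\nabla W\big)$ tend to
$$\frac{H-s}2,\qquad \frac{H+s}2-1,\qquad \frac{H+s}2-2 .$$
Since $E\ge0$, for each $s\in(4-H,H)$ there is $c>0$ such that
$$\big(e^{sR}\Phi(R)\big)'\ge c\,e^{sR}\int_{S_R}|E|$$
for large $R$. Now $\Phi(R)=O(e^{(H-\delta)R})$. So for $4-H<s<\delta-H$ the nondecreasing function $e^{sR}\Phi(R)$ tends to $0$, and hence $\Phi(R)\le0$ for large $R$. Taking $s=3$, we find that $e^{3R}\Phi(R)$ is bounded and that $\int V^3|E|<\infty$.

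\smallskip\noindent{\bf Step 3}: {\it Decay of $h$.} We use Agmon's weights \cite{Ag}. Let $s=H/2-4$ and $\varphi=\min\{\rho,\ R-s(\rho-R)\}$. Let $\tilde h=\chi(\rho-R_1)h$ with $R_1$ large and fixed, and put $v=e^\varphi\tilde h$. Because $\delta>4$, we have $v\in W^{1,2}(M)$. Integration by parts, \eqref{Lh} and Step 2 give
$$\int|\nabla v|^2-(8+s^2)|v|^2\le\int e^{2\varphi}\la L\tilde h,\tilde h\ra\le C+\epsilon\int\big(|v|^2+|\nabla v|^2\big).$$
Here $\epsilon\to0$ as $R_1\to\infty$, and $C$ does not depend on $R$. From $\Delta\rho\ge H$ we have $\int|\nabla v|^2\ge\frac{H^2}4\int|v|^2$. Since $\frac{H^2}4-s^2-8=4H-24>0$, the $W^{1,2}$ norm of $v$ is bounded independently of $R$. Letting $R\to\infty$ proves \eqref{fin}. \qed

\medskip
Next we produce a chart from curvature decay. We use almost flat Cartan connections, as Min-Oo and Ruh did for compact spaces \cite{MR}. For K\"ahler manifolds, a boundary structure was constructed from curvature decay by Pinoy \cite{P}.

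\begin{theo}\label{develop}
Let $X$ have a pole, or a domain as in Theorem \ref{curv}, and suppose that \eqref{decay} holds with $\alpha>6$. Then $X$ is asymptotic to $M$ of order $\alpha$.
\end{theo}
\begin{proof}
We work on the simply connected end $\Omega=\{r\ge r_1\}$, with $r_1$ large. Let $G$ be the isometry group of $M$, with Cartan decomposition $\mathfrak k\oplus\mathfrak p$. The isotropy group $G_o$ is the stabilizer of $Rm_0$ in $O(N)$. Consider the orthonormal frames in which $Rm_0$ is the point of its orbit nearest to $Rm$. They form a $G_o$-bundle over $\Omega$. On it, split the Levi-Civita form as $\omega_{\mathfrak k}+a$ with $a\perp\mathfrak k$. Projecting $\nabla Rm$ to the tangent space of the orbit shows that $|a|\le C|\nabla Rm|$.

The sum of $\omega_{\mathfrak k}$ and the $\mathfrak p$-valued solder form defines a connection $\varpi$ on the associated $G$-bundle. By the structure equations, its curvature is bounded by $C(|a|+|Rm-Rm_0|)\le Ce^{-\alpha r}$. The associated bundle with fibre $M$ has a tautological section, whose covariant differential is an isometry.

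The largest principal curvature $\lambda$ of the level sets of $r$ satisfies $\lambda'\le4+Ce^{-\alpha r}-\lambda^2$. So the flow of $\partial_r$ for time $s\ge0$ stretches vectors by at most $Ce^{2s}$. For a unit vector $v\in\mathfrak p$ the operator $\mathrm{ad}\,v$ has norm $2$, so parallel transport along this flow distorts the adjoint bundle by at most $e^{2s}$. Let $\varpi_s$ be the pullback of $\varpi$ by the horizontal lift of the flow. Then $|\partial_s\varpi_s|\le Ce^{-\alpha r}e^{(4-\alpha)s}$, and the curvature of $\varpi_s$ is at most $Ce^{-\alpha r}e^{(6-\alpha)s}$. Hence $\varpi_s$ converges to a continuous connection $\varpi+O(e^{-\alpha r})$ with trivial holonomy. In a parallel trivialization the tautological section becomes a $C^1$ map $D:\Omega\to M$ with $D^*g_0-g=O(e^{-\alpha r})$. In particular $\rho\circ D\le r+C$.

Paths in $M$ can be lifted by $D$ until the lift meets $\partial\Omega$. So $D$ is unbounded, and it is a covering over the exterior of a large ball. This exterior is simply connected. Each sheet is therefore closed and noncompact, with compact boundary. As $X$ has one end, $D$ is a diffeomorphism between neighbourhoods of infinity. In particular the injectivity radius of $X$ is bounded below \cite{CGT}.

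It remains to smooth $D$. For a distant point $y$ put $\epsilon=e^{-\alpha r(y)}$, and choose a linear isometry $I_y$ within $C\epsilon$ of $dD_y$. On a ball of fixed small radius about $y$, let $D^y=\exp\circ I_y\circ\exp_y^{-1}$. In a radially parallel frame $Rm-I_y^*Rm_0$ is $O(\epsilon)$ in $C^3$, by \eqref{decay}. The Jacobi equation then gives $(D^y)^*g_0-g=O(\epsilon)$ in $C^3$. A geodesic from $y$ develops under $\varpi$ to a curve of curvature $O(\epsilon)$, so $D^y$ is within $C\epsilon$ of $D$. Thus the transition maps $D^{y'}\circ(D^y)^{-1}$ move points by $O(\epsilon)$ and have Hessians of size $O(\epsilon)$ in $C^2$. On slightly smaller balls they are therefore $O(\epsilon)$-close to the identity in $C^4$. Now take the centre of mass of the maps $D^y$ with respect to a uniform partition of unity. The resulting map $D'$ satisfies $D'^*g_0-g=O(e^{-\alpha r})$ in $C^3$. The covering argument applies to $D'$ as well, so $D'$ is the required chart.
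\end{proof}

We close the section with the example promised in Theorem \ref{main}.

\begin{prop}\label{example}
There is a complete metric $g$ on $M$ with $Ric(g)>-Kg$ and $g-g_0\in C^{k,\mu}_4$ for all $k$.
\end{prop}
\begin{proof}
Consider the smooth tensor
$$F=V^{-6}g_0+\phi\,(\Pi_{e_0}-e_0\otimes e_0),\qquad \phi=\frac{3(N-2)}{2(d-1)}\,\theta^2V^{-4}.$$
Let $\mathcal B=-\dv+\frac12\nabla\tr$ be the Bianchi operator. The equation $\mathcal BF=0$ amounts to $(d-1)(\phi'+4\phi\coth2\rho)=6(N-2)\theta V^{-6}$, and this holds. By Lemma \ref{iso} we can solve $L\gamma=2F$ with $\gamma\in C^{k,\mu}_4$ for all $k$. Since $\mathcal BL=(\nabla^*\nabla+K)\mathcal B$, we have $\mathcal B\gamma=0$. So the linearization of $E$ in the direction $\gamma$ is $\frac12L\gamma=F$. For small $\epsilon>0$, the metric $g_0+\epsilon\gamma$ has $E=\epsilon F+O(\epsilon^2V^{-8})>0$.
\end{proof}

\section{A Bochner inequality for maps into $M$}

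Put $p=N-d$ and $z=2d-4$. On $M$ we have the smooth fields
$$x=\theta e_0,\qquad \Theta=\theta^2\Pi_{e_0},\qquad n=N+d\theta^2,\qquad t=n-2-2\Theta ,$$
and
$$\xi=\nabla V^2=2V^2x,\qquad S=\nabla^2V^2=2V^2(I+\Theta),\qquad T=\tfrac12\tr S-S=V^2t .$$
The eigenvalues of $t$ are $t_1=N-2+(d-2)\theta^2$ on the $\FF$-line through $e_0$ and $t_2=t_1+2\theta^2$ on its complement. They satisfy
\begin{equation}\label{t1}
p\le t_1,\qquad \theta^2(p+z)\le t_1\le p+z,\qquad t^{-1}=\frac1{t_2}+\frac{2\Theta}{t_1t_2}.
\end{equation}
We write $\la v,w\ra_*=\la t^{-1}v,w\ra$.

Let $u:(X^N,g)\to M$ be a $C^3$ map, and evaluate all these fields at $u$. In an orthonormal frame of $X$, let $u_i$ and $u_{ij}$ be the components of $du$ and $\nabla du$. Repeated indices $i,j$ are summed. Set
$$\tau=u_{ii},\qquad P=u_i\otimes u_i,\qquad h=P-I .$$
Let $\psi(s)=s^2$ for $s\le\frac12$ and $\psi(s)=s-\frac14$ for $s\ge\frac12$, and define
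$$\Psi=\tr\psi(h),\qquad \zeta=\tr h-\Psi,\qquad \eta=\big(ph+z\tr h+\tfrac p2\zeta\big)x .$$
The function $\Psi$ is $C^{1,1}$ in $h$, because it equals $|h|^2$ minus the squared distance from $h$ to the convex set $\{h\le\frac12\}$. Since $h\ge-I$, the function $\zeta$ is bounded. Finally let $\cC h=(1-\frac K2)\tr h+d\,h_++zh$, and define a vector field $Y=Y[u]$ on $X$ by
\begin{equation}\label{Y}
Y_j=T(u_{ij},u_i)-T(\tau,u_j)+\big\la(\cC h+\tfrac p2\Psi)\xi,u_j\big\ra .
\end{equation}

\begin{theo}\label{bochner}
Suppose that $E\ge0$ and that $u$ solves
\begin{equation}\label{eq}
\tau=-t^{-1}\eta .
\end{equation}
Then $\dv Y\ge0$. Wherever $|h|\le\frac12$, we have $\dv Y\ge c\,(|\nabla du|^2+|h|^2)$, with $c>0$ depending only on $M$.
\end{theo}

The proof consists of an identity and two estimates. Introduce
\begin{align*}
\Lambda_{ij}&=z\big(\la u_i,u_j\ra-\delta_{ij}\big)x+\tfrac p2\,\psi'(h)\big(\la x,u_i\ra u_j+\la x,u_j\ra u_i\big),\\
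Q(h)&=n\la\cR h,h\ra+4d\tr\big((I+\Theta)hh_-\big)-K\tr h\,\tr\big((I+\Theta)h\big),\\
\cD&=Q(h)+p\Psi\tr\big((I+\Theta)P\big)+|\eta|_*^2-|\Lambda|_*^2 .
\end{align*}

\begin{lemm}\label{identity}
For every metric $g$ and every $C^3$ map $u$,
$$\dv Y=\la E,u^*T\ra+V^2\big(|t\nabla du+\Lambda|_*^2-|t\tau+\eta|_*^2+\cD\big).$$
\end{lemm}
\begin{proof}
Let $k$ be a symmetric tensor and let $(e_a)$ be an orthonormal basis at a point of $M$. We have $\la S,k\ra=2V^2\tr k+\frac d{2V^2}\la k_+\xi,\xi\ra$. Differentiating with $\nabla\xi=S$ gives $\sum_a\la\nabla_aS,k\ra e_a=(2\tr k+2d\,k_+)\xi$. By the Ricci identity, $\sum_a(\nabla_aS)ke_a$ equals this vector minus $(\cR k)\xi$. Hence
\begin{align}
\sum_a\la\nabla_aT,k\ra e_a&=\big((N+d-2)\tr k-2d\,k_+\big)\xi=\big(2zk-z\tr k-2\,\cC k\big)\xi,\label{dT1}\\
\sum_a(\nabla_aT)ke_a&=\big((p+z)k-\tr k+d\,k_+\big)\xi .\label{dT2}
\end{align}
For $k=I$ the right side of \eqref{dT2} is $z\xi$. The Ricci identity on $X$ gives $\nabla_ju_{ij}-\nabla_i\tau=E_{ij}u_j+(\cR h)u_i$. Therefore
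$$\dv Y=\la E,u^*T\ra+T(u_{ij},u_{ij})-T(\tau,\tau)+A_1+A_2+A_3,$$
where
\begin{align*}
A_1&=(\nabla_{u_j}T)(u_{ij},u_i)+\big\la(\cC\nabla_jP+\tfrac p2\nabla_j\Psi)\xi,u_j\big\ra,\\
A_2&=-(\nabla_{u_j}T)(\tau,u_j)+\big\la(\cC h+\tfrac p2\Psi)\xi,\tau\big\ra,\\
A_3&=\tr\big(T(\cR h)P\big)+\tr\big((\cC h+\tfrac p2\Psi)SP\big).
\end{align*}

Apply \eqref{dT1} with $k=\nabla_jP=u_{ij}\otimes u_i+u_i\otimes u_{ij}$. The derivatives of $T$ cancel in $A_1$, leaving
$$A_1=z\la\xi,u_{ij}\ra\la u_i,u_j\ra+p\la\psi'(h)u_i,u_{ij}\ra\la\xi,u_j\ra=z\la\xi,\tau\ra+2V^2\la\Lambda_{ij},u_{ij}\ra .$$
Next apply \eqref{dT2} with $k=I+h$. Since $\frac K2-2=z+\frac p2$, we get
$$A_2=-z\la\xi,\tau\ra-2V^2\la\eta,\tau\ra .$$
Finally, $(\cC-\cR)h=2d\,h_--\frac K2\tr h$ and $T=nV^2-S$. Thus
$$A_3=nV^2\la\cR h,P\ra+2d\tr(SPh_-)-\tfrac K2\tr h\,\tr(SP)+\tfrac p2\Psi\tr(SP).$$
Put $P=I+h$ in the first three terms. The part linear in $h$ vanishes, because $\cR I=K$, $\tr S=2nV^2$ and $S_-=0$. The quadratic part is $V^2Q(h)$. Completing the squares proves the lemma.
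\end{proof}

To estimate $\cD$, choose orthonormal frames with $u_a=\sqrt{P_a}\,e_a$ for $1\le a\le N$. Write $h_a=P_a-1$, $\psi_a=\psi(h_a)$, $\psi'_a=\psi'(h_a)$ and $x_a=\la x,e_a\ra$. With the point of $M$ and the basis $(e_a)$ fixed, $\cD$ is a continuous function of $(h_1,\dots,h_N)\in[-1,\infty)^N$. Set
$$\iota=\frac zp,\qquad \lambda_a=\frac{px_a^2}{t_1},\qquad \vartheta=\sum_a\lambda_a=\frac{p\theta^2}{t_1},\qquad \omega=(1+\iota)\vartheta .$$
By \eqref{dim} and \eqref{t1},
\begin{equation}\label{par}
p\ge18,\qquad 0\le\iota\le\tfrac1{11},\qquad \lambda_a\le x_a^2\le\Theta_{aa}\le\theta^2,\qquad \vartheta\le\theta^2\le\omega\le1 .
\end{equation}

\begin{lemm}\label{mono}
If $h_a>\frac12$, then $\partial\cD/\partial h_a>0$.
\end{lemm}
\begin{proof}
Put $U=3n-4-4\Theta$. From $d\,h_+=\sum_ch_c\Pi_{e_c}$ and $K=p+4(d-1)$ we find
$$Q=-p\sum_b(1+\Theta_{bb})h_b^2+\sum_{b\ne c}h_bh_c\big(n-K-K\Theta_{bb}+\la Ue_b,\Pi_{e_c}e_b\ra\big).$$
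The last inner product is symmetric in $b$ and $c$, since $U$ commutes with the $J_l$. Let $m_c=zx+px_ce_c$. Then $\eta=\sum_ch_cm_c+\frac p2\zeta x$. For $h_a>\frac12$ and $c\ne a$ we also have
$$\Lambda_{aa}=h_am_a+px_ae_a,\qquad \Lambda_{ac}=\tfrac p2\sqrt{P_aP_c}\,(x_ce_a+\psi'_cx_ae_c).$$
The other entries of $\Lambda$, and $\zeta=\frac14+\sum_{c\ne a}(h_c-\psi_c)$, do not depend on $h_a$. Hence
\begin{align*}
\frac{\partial\cD}{\partial h_a}={}&\frac{\partial Q}{\partial h_a}+p\tr\big((I+\Theta)P\big)+p(1+\Theta_{aa})\Psi+2\la m_a,\eta-\Lambda_{aa}\ra_*\\
&-\frac{p^2}2\sum_{c\ne a}P_c\,|x_ce_a+\psi'_cx_ae_c|_*^2 .
\end{align*}
By \eqref{t1} we have $|v|_*^2\le|v|^2/t_1$ and
$$\la m_a,x\ra_*=\iota\vartheta+\lambda_a,\qquad x_a\la m_a,e_a\ra_*\le(1+\iota)\lambda_a,$$
$$\la m_a,m_c\ra_*=z(\iota\vartheta+\lambda_a+\lambda_c)+\frac{2p^2}{t_1t_2}x_ax_c\Theta_{ac}\qquad(c\ne a).$$
When we substitute these, the terms containing $h_a$ cancel. We obtain
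\begin{equation}\label{der}
\begin{split}
\frac1p\frac{\partial\cD}{\partial h_a}\ge{}&n-\frac\kappa4-2(1+\iota)\lambda_a-\frac{\vartheta-\lambda_a}2\\
&+\sum_{c\ne a}\Big[\Big(\beta_c+\frac{2k_c}p\Big)h_c+\kappa\psi_c-\frac{\lambda_a}2P_c(\psi'_c)^2\Big],
\end{split}
\end{equation}
where
$$\sigma=\Theta_{aa}-\lambda_a\in[0,1-\lambda_a],\qquad \kappa=1+\sigma-\iota\vartheta,\qquad \beta_c=1-\sigma-\tfrac12\lambda_c-\epsilon_c,$$
$$\epsilon_c=\frac{2(K-n)+4(d-1)(\Theta_{aa}+\Theta_{cc})}p-\iota(1+2\iota)\vartheta-2\iota(\lambda_a+\lambda_c),$$
$$k_c=\la Ue_a,\Pi_{e_c}e_a\ra+\frac{2p^2}{t_1t_2}x_ax_c\Theta_{ac}.$$
The first line on the right of \eqref{der} is at least $N-\frac12$, because $\kappa\le2$ and $2(1+\iota)\vartheta\le d\theta^2$.

\smallskip\noindent{\bf Claim 1}: $\iota\vartheta\le\epsilon_c\le\frac8{11}$.

Since $K-n\ge z$ and $4(d-1)\ge2z$, we have $\epsilon_c\ge2\iota-\iota(1+2\iota)\vartheta$. This is at least $\iota\vartheta$ because $\omega\le1$. Dropping the negative terms and using $\Theta_{aa},\Theta_{cc}\le\theta^2\le1$ gives $\epsilon_c\le(12d-16)/p\le\frac8{11}$.

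\smallskip\noindent{\bf Claim 2}: $\dfrac{2k_c}p\ge-\dfrac1{15}$ and $\sum_{c\ne a}k_c\le(d-1)(3N+3d-4)+\frac12$.

With $s=|\Pi_{e_c}e_a|$, the first term of $k_c$ is at least $(3n-4)s^2-4s\ge-\frac1{14}$. The second is at least $-\frac12$, since $|x_ax_c|\le\frac12$ and $|\Theta_{ac}|\le\frac12$. So $k_c\ge-\frac35$, which gives the first inequality. For the second, $\sum_c\Pi_{e_c}=dI$ shows that the first terms add up to $(d-1)U_{aa}$. Also $\sum_{c\ne a}x_ax_c\Theta_{ac}=x_a^2(\theta^2-\Theta_{aa})\le\frac14$.

\smallskip\noindent{\bf Claim 3}: For all $s\ge-1$,
$$\phi_c(s):=\beta_cs+\kappa\psi(s)-\frac{\lambda_a}2(1+s)\psi'(s)^2-\frac{1+s}{15}\ge-0.56 .$$

First let $s=-v$ with $0\le v\le1$. By Claim 1, $\beta_c\le1-\iota\vartheta\le\kappa$. So $\phi_c\ge-(1-v)(v+2v^2+\frac1{15})$. This cubic has its minimum on $[0,1]$ at $v=(2+\sqrt{26.4})/12$, where it exceeds $-0.555$.

Next let $0\le s\le\frac12$. Then $2\lambda_a(1+s)s^2\le\frac32\lambda_as$, and $\sigma+\frac12\lambda_c+\frac32\lambda_a\le\frac32$. Therefore
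$$\phi_c\ge\big(1-\tfrac8{11}-\tfrac32\big)s+\tfrac{10}{11}s^2-\tfrac1{10}\ge-0.49 .$$

For $s\ge\frac12$ the function $\phi_c$ is affine, with slope $2-\epsilon_c-\iota\vartheta-\frac12(\lambda_a+\lambda_c)-\frac1{15}>0$. This proves Claim 3.

\smallskip
Now write $k_ch_c=k_cP_c-k_c$ in \eqref{der}. Claims 2 and 3 give
$$\frac1p\frac{\partial\cD}{\partial h_a}\ge N-\frac12-0.56(N-1)-\frac{2(d-1)(3N+3d-4)+1}{N-d}.$$
The last fraction decreases with $N$. For $d=2$ and $N\ge20$ the right side is at least $8.8-\frac{125}{18}>0$. For $d=4$ and $N\ge48$ it is at least $21.12-\frac{913}{44}>0$.
\end{proof}

\begin{lemm}\label{box}
If $h_a\le\frac12$ for all $a$, then $\cD\ge0$. If $|h|\le\frac12$, then $\cD\ge\frac p3|h|^2$.
\end{lemm}
\begin{proof}
Here $\Psi=|h|^2$, $\psi'(h)=2h$ and $0\le P\le\frac32$. Let $h^\circ$ be the traceless part of $h$. Then $|\tr h|\,|h^\circ|\le\frac12\sqrt N|h|^2$.

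First, $|\Lambda|\le\theta(z+3p)|h|$, so
\begin{equation}\label{b1}
p^{-1}|\Lambda|_*^2\le\vartheta(3+\iota)^2|h|^2\le9\omega|h|^2 .
\end{equation}

Second, $(I+\Theta)h_+$ commutes with the $J_l$, so it is orthogonal to $h_-$. Using $\cR I=K$ and $\tr(I+\Theta)=n$, we get
\begin{equation}\label{b2}
\begin{split}
Q&=n\la\cR h^\circ,h^\circ\ra+4d\tr\big((I+\Theta)h_-^2\big)-K\tr h\,\tr(\Theta h^\circ)\\
&\ge-4p|h^\circ|^2-\omega\big(4d+\tfrac12K\sqrt{dN}\big)|h|^2 .
\end{split}
\end{equation}

Third, we keep only the component of $\eta$ along $e_0$. Let $h_{00}=\la he_0,e_0\ra$. Since $\zeta^2\ge-4\Psi\tr h$,
\begin{equation}\label{b3}
\begin{split}
p^{-1}|\eta|_*^2&\ge\vartheta\big(h_{00}+\iota\tr h+\tfrac12\zeta\big)^2\\
&\ge\vartheta\big((h_{00}+\iota\tr h)(\tr h-\Psi)-\Psi\tr h\big)\\
&\ge-\tfrac12\omega\sqrt N|h|^2-\Psi\big(\tr(\Theta P)+\omega\tr h\big).
\end{split}
\end{equation}
In the last line we used $h_{00}\tr h\ge-|\tr h|\,|h^\circ|$ and $\vartheta h_{00}\le\tr(\Theta P)$.

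Combining \eqref{b1}--\eqref{b3} with $\tr h=\tr P-N$ gives
$$p^{-1}\cD\ge(1-\omega)\big(|h|^2\tr P-4|h^\circ|^2\big)+\omega\,b\,|h|^2,$$
where
$$b=N-13-\frac{4d}p-\Big(1+\frac{K\sqrt d}p\Big)\frac{\sqrt N}2 .$$
The quotient $b/\sqrt N$ increases with $N$. We have $b>0.45$ for $(d,N)=(2,20)$ and $b>22$ for $(d,N)=(4,48)$. So $b>\frac13$ in all cases.

If $\tr P\ge4$, the first bracket is nonnegative. If $\tr P<4$, then $|h|^2\ge(N-4)^2/N>6$ while $|h^\circ|^2\le|P|^2\le\frac32\tr P$, so it is again nonnegative. If $|h|\le\frac12$, then $\tr P\ge10$ and the bracket is at least $6|h|^2$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{bochner}}: By Lemma \ref{mono}, lowering to $\frac12$ each eigenvalue $h_a>\frac12$ decreases $\cD$. Lemma \ref{box} then shows that $\cD\ge0$ always. Since $T>0$, Lemma \ref{identity} and \eqref{eq} give $\dv Y\ge|t\nabla du+\Lambda|_*^2+\cD\ge0$. Where $|h|\le\frac12$ we have $|\Lambda|\le C|h|$ and $\cD\ge\frac p3|h|^2$, and the second assertion follows. \qed

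\section{Proof of Main Theorems}

We first solve \eqref{eq}. The Liouville argument in the next proof is modelled on the one for harmonic maps in \cite{HJW}.

\begin{lemm}\label{exist}
Let $X^N$ be a compact connected Riemannian manifold with nonempty smooth boundary. Every smooth map $\partial X\to B_R$ extends to a $C^3$ solution $u:X\to B_R$ of \eqref{eq}.
\end{lemm}
\begin{proof}
Identify $M$ with $\RR^N$ by normal coordinates at $o$. For $s\in[0,1]$ consider the equation $\tau=-st^{-1}\eta$, with the boundary values multiplied by $s$. We have $\la x,\eta\ra\le p\la Px,x\ra+(z+\frac p2)\tr P\le t_1\tr((I+\Theta)P)$. So every solution satisfies
$$\Delta(V^2\circ u)=2V^2\big(\tr((I+\Theta)P)-s\la x,\eta\ra/t_1\big)\ge0 .$$
Hence $u(X)\subset B_{sR}$. For $s=0$ the only solution is $u\equiv o$, and the linearization there is the Laplacian. By Leray--Schauder degree theory and elliptic regularity, it suffices to bound $|du|$ uniformly.

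Suppose that there is no such bound, and rescale the domain at maximum points of $|du|$. The $W^{2,q}$ estimates give a $C^1_{loc}$ limit $u$, which is nonconstant and takes values in $B_R$. It is defined either on $\RR^N$ or on a half-space, and in the second case it is constant on the boundary. Since $\zeta$ is bounded, the limit solves $\tau=-st^{-1}(pP+z\tr P)x$ for some $s\in[0,1]$. Let $\varphi$ be a radial function on $M$ with $\nabla\varphi=spx/t_1$. Then
$$|\tau+P\nabla\varphi|\le\Big(\frac{2p}{t_1t_2}+\frac z{t_1}\Big)|du|^2\le|du|^2 .$$
For $y\in M$, the function $f_y=\cosh\mathrm{dist}(y,\cdot)$ satisfies $\nabla^2f_y\ge f_yg_0$ and $|\nabla f_y|\le f_y$. It follows that
$$\dv\big(e^{\varphi\circ u}\nabla(f_y\circ u)\big)\ge0 .$$

If $v$ is a bounded subsolution on $\RR^N$ of a uniformly elliptic equation in divergence form, the averages of $\sup v-v$ over large concentric balls tend to $0$. This follows from the weak Harnack inequality \cite[Theorem 8.18]{GT}. In the half-space case, let $y$ be the boundary value and extend $v=f_y\circ u-1$ by zero. The extension is a subsolution which vanishes on a half-space, so $v=0$. In the case of $\RR^N$, choose a finite $\epsilon$-net $\{y_j\}$ of the image of $u$. There is a point at which every $\mathrm{dist}(y_j,u)$ is within $\epsilon$ of its supremum. One of these distances is at most $\epsilon$ there, so the image has diameter at most $4\epsilon$. In both cases $u$ is constant, a contradiction.
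\end{proof}

Next we estimate the flux. If $X$ has a chart as in Theorem \ref{chart}, let $X_R$ be the compact region bounded by $S_R$. Let
$$\mathfrak m(R)=\int_{S_R}\la Y[\mathrm{id}],\nu\ra ,$$
where $\mathrm{id}$ is the chart, regarded as a map into $M$.

\begin{lemm}\label{mass}
$\mathfrak m(R)\to0$ as $R\to\infty$.
\end{lemm}
\begin{proof}
Put $\varepsilon=|\gamma|+|\nabla\gamma|$ and consider the identity map $(M,g_R)\to(M,g_0)$, with $g_R$ as in \eqref{gR}. Since $\nabla^2\gamma$ is bounded, $|E(g_R)|\le C(|E(g)|+\varepsilon)$. The quantities $h$, $\nabla du$, $\eta$ and $\Lambda$ are $O(\varepsilon)$, and $\cD=O(\varepsilon^2)$. Now compare Lemma \ref{identity} with \eqref{poh} for $W=\nabla V^2$, computing both with $g_R$. The leading terms $\la E,T\ra$ agree, so
$$\big|\dv\big(Y-\hat E\,\nabla V^2\big)\big|\le CV^2\big(\varepsilon^2+|E(g)|\big).$$
The vector field on the left vanishes on $B_R$. Integrating over $B_{R+1}$ gives
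$$\big|\mathfrak m(R+1)-\sinh(2R+2)\,\Phi(R+1)\big|\le C\int_{\rho\ge R}V^2\big(\varepsilon^2+|E(g)|\big).$$
The lemma follows from \eqref{fin}.
\end{proof}

\begin{lemm}\label{flux}
{\rm(a)} Let $X$ be as in Theorem \ref{ball}, and let $u:X\to M$ be a $C^3$ extension of the boundary isometry. Write $du(\nu)=e_0+Z$. Then
$$\int_{\partial X}\la Y,\nu\ra\le-\int_{\partial X}V^2|Z|^2 .$$
{\rm(b)} Let $R$ be large, and let $u:X_R\to M$ be a $C^3$ map equal to the identity on $S_R$. Write $du(\nu)=\nu+Z$. Then, with $C$ independent of $u$ and $R$,
$$\int_{S_R}\la Y,\nu\ra\le\mathfrak m(R)-\int_{S_R}V^2|Z|^2+C\int_{S_R}V^2\big(|\gamma|^2+|\nabla\gamma|^2\big).$$
\end{lemm}
\begin{proof}
Let $A$ be the second fundamental form of the boundary and let $\tau'$ be the tension field of the boundary map. Let $i,j$ run over a tangential frame. Put $w=du(\nu)$ and $P'=u_i\otimes u_i$, so that $P=P'+w\otimes w$. We have
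$$u_{i\nu}=\nabla_iw-A_{ij}u_j,\qquad u_{ii}=\tau'+(\tr A)w,\qquad \la\cC(w\otimes w)\xi,w\ra=-\tfrac p2|w|^2\la\xi,w\ra .$$
Insert these in \eqref{Y} and integrate the term $T(\nabla_iw,u_i)$ by parts. The flux becomes the integral of
$$B(w)=-\la A,u^*T\ra-(\tr A)\,T(w,w)+\la\ell,w\ra-pV^2\zeta(w)\la x,w\ra ,$$
where
$$\ell=-2T\tau'-(\nabla_{u_i}T)u_i+\cC(P'-I)\xi+\tfrac p2(\tr P'-N)\xi .$$
The vector $\ell$ depends only on the boundary map and the boundary metric.

Let $A_0$ be the second fundamental form of $S_R\subset M$. For the data of $B_R$ itself we have $\tau'=-(\tr A_0)e_0$ and $P'=I-e_0\otimes e_0$. The last two terms of $\ell$ then cancel, and \eqref{dT2} gives
\begin{equation}\label{model}
\ell=2(\tr A_0)Te_0+p\xi .
\end{equation}
Moreover $B(e_0)=0$ for these data, since $\la A_0,T\ra=(\tr A_0)T(e_0,e_0)+p|\xi|$.

In case (a), replacing $A$ by $A_0$ can only increase $B$. We do so, and set $\varepsilon=0$ and $\nu=e_0$. In case (b), set $\varepsilon=|\gamma|+|\nabla\gamma|$ and note that $\int B(\nu)=\mathfrak m(R)$. In both cases it now suffices to prove that
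\begin{equation}\label{goal}
B(\nu+Z)\le B(\nu)-V^2|Z|^2+CV^2\varepsilon^2 .
\end{equation}

The gradient of $\zeta$ in $w$ is $2\max(3-2P,0)\,w$. Since $w\otimes w\le P$, its norm is at most $2\max_{s\ge0}(3-2s)\sqrt s=2\sqrt2$. So $\zeta$ is $3$-Lipschitz in $w$, and $|\zeta(w)|\le3|Z|+C\varepsilon$. With $Z_0=\la Z,e_0\ra$, formula \eqref{model} gives
\begin{align*}
B(w)-B(\nu)\le{}&-(\tr A)T(Z,Z)+CV^2\varepsilon|Z|\\
&+pV^2\theta\big(2Z_0-\zeta(w)+\zeta(\nu)-\zeta(w)Z_0\big).
\end{align*}
We claim that $2Z_0-\zeta(w)+\zeta(\nu)\le8|Z|^2+C\varepsilon(|Z|+\varepsilon)$. For $|Z|\ge1$ this follows from the Lipschitz bound. For $|Z|\le1$ it follows from $\tr h-|h|^2\le\zeta\le\tr h$, because $\tr h(w)=\tr h(\nu)+2\la\nu,Z\ra+|Z|^2$ and $|h(w)|\le3|Z|+C\varepsilon$. Finally $T\ge pV^2$ and $\tr A\ge H-C\varepsilon\ge19$. Hence
$$B(w)-B(\nu)\le-8pV^2|Z|^2+CV^2\varepsilon(|Z|+\varepsilon),$$
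which implies \eqref{goal}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{ball}}: Extend the boundary isometry to a solution $u:X\to B_R$ of \eqref{eq}. Theorem \ref{bochner} and Lemma \ref{flux}(a) force $Z=0$ and $\dv Y=0$. So $h$ vanishes on $\partial X$, and it vanishes wherever $|h|\le\frac12$. As $X$ is connected, $h\equiv0$. Thus $u$ is a local isometry taking boundary to boundary and interior to interior. It is therefore a covering of $B_R$, and hence an isometry. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}}: The last assertion is Proposition \ref{example}. For the first, take the chart of Theorem \ref{chart}. By \eqref{fin} there are radii $R_k\to\infty$ with $\int_{S_{R_k}}V^2(|\gamma|^2+|\nabla\gamma|^2)\to0$. Let $u^k:X_{R_k}\to M$ solve \eqref{eq} and equal the identity on the boundary. Denote the associated quantities by $h^k$ and $Z^k$. Theorem \ref{bochner}, Lemma \ref{mass} and Lemma \ref{flux}(b) give
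\begin{equation}\label{small}
\int_{\{|h^k|\le1/2\}}|\nabla du^k|^2+\int_{S_{R_k}}|Z^k|^2\longrightarrow0 .
\end{equation}

Let $\phi_k=\min(|h^k|,\frac12)$. On the boundary $\phi_k\le C(|Z^k|+|\gamma|)$. So \eqref{small} shows that $\int_{X_{R_k}}|\nabla\phi_k|^2$ and $\int_{S_{R_k}}\phi_k^2$ tend to $0$. Fix $R_0$ such that $\Delta_g\rho\ge H/2$ outside $X_{R_0}$. Integrating $\dv(\phi_k^2\nabla\rho)$ yields
$$\int_{X_{R_k}\setminus X_{R_0}}\phi_k^2\le C\int_{X_{R_k}}|\nabla\phi_k|^2+C\int_{S_{R_k}}\phi_k^2\longrightarrow0 .$$
By the Poincar\'e inequality, $\phi_k\to0$ in $L^2_{loc}(X)$. After passing to a subsequence, $h^k\to0$ almost everywhere.

Let $\chi_k$ be a fixed smooth function of $|h^k|^2$ which equals $1$ near $h^k=0$ and vanishes for $|h^k|\ge\frac12$. The tensors $\chi_k(u^k)^*Rm_0$ are bounded, and by \eqref{small} their covariant derivatives tend to $0$ in $L^2$. So a subsequence converges in $L^2_{loc}$ to a parallel tensor $Rm_\infty$ which lies in the orbit of $Rm_0$. To identify it, we use the Ricci identity
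$$\nabla_iu_{jl}-\nabla_ju_{il}=R^M(u_i,u_j)u_l-du\big(R^X(e_i,e_j)e_l\big)$$
for $u=u^k$. Pair it with $\chi_k\,du^k$ and with a compactly supported test tensor, and integrate by parts. The left side tends to $0$ by \eqref{small}, and we obtain $Rm_\infty=Rm(g)$. Thus $X$ is locally symmetric with the curvature tensor of $M$. Being complete, it is covered by $M$.

The set $\{\rho\ge R_0\}\subset X$ is simply connected. Its lifts are disjoint closed noncompact subsets of $M$ with compact boundary. Since $M$ has one end, there is only one lift. Hence $X$ is isometric to $M$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{einstein} and Theorem \ref{curv}}: An Einstein manifold asymptotic to $M$ has $E=0$, so by Theorem \ref{chart} it is asymptotic to $M$ of some order greater than $4$. Under the hypotheses of Theorem \ref{curv}, the same conclusion is given by Theorem \ref{develop}. In both cases Theorem \ref{main} applies. \qed

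\end{document}
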